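# The Wilks phenomenon for the value of a concave regression function or a log-concave density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Doss conjectured that the likelihood ratio statistic for the value of a concave regression function at a point has a limit law free of nuisance parameters, and that the same law arises for log-concave densities. We prove both conjectures. In regression we need only finite variances, a local condition on the design, and an expansion of any order $\alpha>1$ at the point. The whole likelihood ratio profile converges, which gives asymptotically exact confidence intervals, the limit law of their endpoints, and local power. The restriction $\alpha>1$ is sharp: at every corner of the regression function the statistic diverges under the null hypothesis.

## 1. Introduction

### 1.1 Models

Let $r_0$ be concave, let $x_0$ be an interior point of its domain, and put $v_0=r_0(x_0)$. All optimizations below are over concave functions $r$.

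**Regression.** We observe $Y_{ni}=r_0(x_{ni})+\xi_{ni}$, $1\le i\le n$. The design points are deterministic, and $r_0$ is continuous on an interval containing them. Set
$$T_n(v)=\min_{r(x_0)=v}\sum_i(Y_{ni}-r(x_{ni}))^2-\min_r\sum_i(Y_{ni}-r(x_{ni}))^2 .$$

**Density estimation.** We observe i.i.d. $X_1,\dots,X_n$ with density $e^{r_0}$. With both suprema restricted to $\int e^r=1$, set
$$T_n(v)=2\sup_r\sum_i r(X_i)-2\sup_{r(x_0)=v}\sum_i r(X_i).$$

Estimators are taken to be affine between consecutive points of the *grid*, which consists of $x_0$ and the design points or observations.

### 1.2 Previous results

Doss [5] considered regression with i.i.d. sub-Gaussian errors of variance $\sigma^2$, a nearly uniform design, and $r_0$ twice continuously differentiable near $x_0$ with $r_0''(x_0)<0$. He conjectured that $T_n(v_0)\Rightarrow\sigma^2\mathbb D$ for a universal $\mathbb D$. He proved this under an unverified assumption: that the contribution to $T_n$ from outside an $n^{-1/5}$-neighbourhood of $x_0$ is negligible. In his concluding section he predicted the same limit for log-concave densities. I know of no earlier proof of either statement.

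Wilks theorems are known for the value of a monotone function (Banerjee and Wellner [2], Groeneboom and Jongbloed [10]) and for the mode of a log-concave density (Doss and Wellner [6]).

The limit theory of the unconstrained estimators is due to Groeneboom, Jongbloed and Wellner [11, 12], building on Mammen [13], and to Balabdaoui, Rufibach and Wellner [1]. Ghosal and Sen [9] treat even integers $\alpha$, uniform random designs, and errors with an exponential moment. Deng, Han and Sen [4] obtain pivotal intervals from a different statistic, the locally normalized error; in regression they assume sub-Gaussian errors and even $\alpha$. Cai, Low and Xia [3] construct conservative adaptive intervals under Gaussian noise.

### 1.3 New results

We assume:

**(S)** For some $\alpha\ge1$, $\beta\in\mathbb R$ and $\gamma>0$,
$$r_0(x_0+x)=v_0+\beta x-\gamma|x|^\alpha+o(|x|^\alpha)\qquad(x\to0).$$

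In the density model put $\sigma=1$ and $p=e^{v_0}$. In regression let $F_n$ be the empirical distribution function of the design, and assume also:

**(D)** For some $p>0$, $\{F_n(x_0+s_n)-F_n(x_0)\}/s_n\to p$ whenever $s_n\to0$ and $\liminf n^{1/(2\alpha+1)}|s_n|>0$.

**(E)** For each $n$ the errors are independent and centred. The family $\{\xi_{ni}^2\}$ is uniformly integrable. Moreover $\operatorname{Var}\xi_{ni}=\varsigma(x_{ni})^2$, where $\varsigma$ is continuous at $x_0$ and $\sigma:=\varsigma(x_0)>0$.

Condition (E) covers all nondegenerate centred i.i.d. errors with finite variance. Doss's design assumptions imply (D) with $\alpha=2$ and $p=1$. Condition (D) also holds almost surely for an i.i.d. design with $F'(x_0)=p>0$, since $\|F_n-F\|_\infty=O(\sqrt{\log n/n})$. So random designs are covered by conditioning.

Define
$$h_n=\Big(\frac{\sigma^2}{np\gamma^2}\Big)^{1/(2\alpha+1)},\qquad a_n=\gamma h_n^\alpha,\qquad\text{so that}\quad nph_na_n^2=\sigma^2 .$$
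The *rescaling* of a function $r$ is
$$g(t)=\{r(x_0+h_nt)-v_0-\beta h_nt\}/a_n .$$
The rescaling $f_n$ of $r_0$ converges locally uniformly to $\psi(t)=-|t|^\alpha$. Let $W$ be a standard two-sided Brownian motion.

**Theorem 1 (the limit).** *Let $\alpha>1$. Almost surely the following hold.*

*(a) For every $\mu\in\mathbb R$ there is a unique concave $g_\mu:\mathbb R\to\mathbb R$ for which some continuous $D\ge0$ satisfies*
$$D''=(\psi-g_\mu)\,dt+dW+\mu\delta_0,\qquad D=0\ \text{ on }\operatorname{supp}g_\mu''.$$
*The map $m(\mu)=g_\mu(0)$ is an increasing homeomorphism of $\mathbb R$. Write $\mu(y)$ for its inverse.*

*(b) The function*
$$\mathbb T(y)=2\max_\mu\Big\{\mu y-\int_0^\mu m(s)\,ds\Big\}$$
*is strictly convex, with minimum $0$ at $g_0(0)$. It satisfies*
$$\mathbb T(y)=2y\mu(y)+\int_{\mathbb R}\big(g_0^2-g_{\mu(y)}^2\big)\,dt,$$
*and the integral converges absolutely.*

*In addition, for each $y$ the law of $\mathbb T(y)$ has no atoms.*

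Put $\mathbb D_\alpha=\mathbb T(0)$. Its law depends only on $\alpha$.

**Theorem 2 (Wilks phenomenon).** *In either model, under the assumptions above with $\alpha>1$,*
$$\sigma^{-2}T_n(v_0+a_n\,\cdot\,)\Rightarrow\mathbb T$$
*in the topology of locally uniform convergence. Jointly with this, the rescaled unconstrained and null-constrained estimators converge to $g_0$ and $g_{\mu(0)}$ in the same topology. In particular,*
$$T_n(v_0)\Rightarrow\sigma^2\mathbb D_\alpha=\sigma^2\int_{\mathbb R}\big(g_0^2-g_{\mu(0)}^2\big)\,dt .$$

Doss defines $\mathbb D$ by this integral of the two limit processes, with drift $-12t^2$. The map $g\mapsto s^{1/2}g(s\,\cdot)$ with $s^{5/2}=12$ turns our drift into his, and preserves both white noise and the integral. So the case $\alpha=2$ proves both conjectures.

The joint convergence also shows that his remainder term converges in law to a tail of this absolutely convergent integral, and is therefore negligible. As a by-product, the limit law of the concave least squares estimator holds without exponential moments.

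The next statement follows directly from Theorems 1 and 2.

**Corollary.** *Let $\alpha>1$, $d>0$ and $\hat\sigma\to\sigma$ in probability. Put $C_n=\{v:T_n(v)\le\hat\sigma^2d\}$. For every $y$,*
$$P(v_0+a_ny\in C_n)\to P(\mathbb T(y)\le d).$$
*Thus quantiles of $\mathbb D_\alpha$ give asymptotically exact coverage at every level. The endpoints of $(C_n-v_0)/a_n$ converge jointly in law to the two roots of $\mathbb T=d$.*

Condition (S) with $\alpha=1$ says exactly that $r_0$ is not differentiable at $x_0$.

**Theorem 3 (failure at corners).** *In regression, assume (S), (D) and (E) with $\alpha=1$. Then $T_n(v_0)\to\infty$ in probability. Hence the coverage of $C_n$ tends to zero for every fixed $d$.*

**Method.** We do not estimate Doss's remainder. Instead we add $\mu g(0)$ to the log-likelihood, as in the Lagrange multiplier treatment of monotone problems in [10]. The profile $T_n$ is then a Legendre transform determined by the values of these tilted estimators *at the single point $x_0$*, so local convergence suffices. Uniqueness in the limit comes from an inequality of Caccioppoli type, a device from elliptic regularity theory.

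## 2. Deterministic estimates

*Data* on an open interval $I\ni0$ consist of a locally finite measure $\nu$, a continuous concave function $f$ on an interval carrying $\nu$, and a càdlàg function $Z$. Write $Z(J)$ for the increment of $Z$ over an interval $J$, counting a jump at an endpoint if that endpoint belongs to $J$. Integrals against $dZ$ are defined by parts.

The superlevel sets of a continuous concave function $\rho$ are intervals. The layer-cake formula therefore gives
$$\Big|\int_J\rho\,dZ\Big|\le3\sup_J|\rho|\,\sup_{J'\subset J}|Z(J')|.\tag{1}$$

A concave $g:I\to\mathbb R$ is a *fit* to the data if there is a continuous $D\ge0$ such that
$$D''=(f-g)\nu+dZ,\qquad g\text{ is affine on each component of }\{D>0\}.$$
Zeros of $D$ are *contacts*. A component of $\{D>0\}$ with a contact at each end is a *gap*. At a contact $t$ we have $D'(t-)\le0\le D'(t+)$.

This is the characterization of [12]. Indeed, suppose that $\nu$ and $dZ$ are carried by a finite set, and that a piecewise affine $g$ maximizes
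$$\int g\,dZ-\tfrac12\int(g-f)^2d\nu\tag{2}$$
over concave functions. Let $\varrho=(f-g)\nu+dZ$ and $D(t)=\int(t-s)_+\,\varrho(ds)$. Affine perturbations show that $\varrho$ annihilates affine functions, so $D$ vanishes outside the convex hull of the finite set. The perturbation $-(t-\cdot)_+$ gives $D(t)\ge0$. At a kink $t$ of $g$ the opposite perturbation is also allowed, so $D(t)=0$. Thus $g$ is a fit on $\mathbb R$.

The following lemmas adapt the localization strategy of [12, 13].

**Lemma 1.** *Let $g$ be a fit and $\rho=f-g$.*

*(a) If $a<b$ are contacts in the domain of $f$ and $\nu(a,b)>0$, then some $z\in[a,b]$ satisfies $|\rho(z)|\le\sup_{J\subset[a,b]}|Z(J)|/\nu(a,b)$.*

*(b) If $(a,b)$ is a gap with endpoints in the domain of $f$, then some interval $J$ with $(a,b)\subset J\subset[a,b]$ satisfies*
$$\int_J\rho^2d\nu\le-\int_J\rho\,dZ.$$

*Proof.* (a) The signs of $D'$ at the contacts give
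$$\int_{(a,b)}\rho\,d\nu+Z((a,b))\le0\le\int_{[a,b]}\rho\,d\nu+Z([a,b]).$$
Apply the intermediate value theorem.

(b) Include an endpoint in $J$ exactly when $\rho$ is negative there. Integrate $\int_J\rho\,dD'$ by parts. By this choice, both boundary terms are nonpositive. The remaining term is $-\int_a^b\rho'D'=\int_{(a,b)}D\,d\rho'$, which is nonpositive because $\rho$ is concave on $[a,b]$. Finally, $dD'=\rho\,d\nu+dZ$. ∎

With $J$ ranging over intervals, define
$$\Delta(R)=\sup_{J\subset[-R,R]}\frac{\big|\nu(J)-|J|\big|}{R}+\sup_{[-R,R]}\frac{|f-\psi|}{R^\alpha},\qquad \Gamma(R)=\sup_{J\subset[-R,R]}\frac{|Z(J)|}{R^{\alpha+1}} .$$
From now until Section 7 we assume $\alpha>1$.

**Lemma 2.** *For each $\epsilon\in(0,1)$ there is $c=c(\epsilon)\in(0,1)$ with the following properties.*

*(a) Suppose $\Delta(R)\le c$. Let $\ell$ be affine, $\rho=f-\ell$ and $B=\sup_{[-R,R]}|\rho|$. For every interval $J\subset[-R,R]$ of length at least $\epsilon R$,*
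$$B\ge cR^\alpha,\qquad\int_J\rho^2d\nu\ge cRB^2 .$$

*(b) If $\Delta(R)\le c$ and $\Gamma(R)<c^2/3$, every gap contained in $[-R,R]$ has length less than $\epsilon R$.*

*(c) Put $\eta_0=c(1/2)^2/4$. Suppose $\Delta+\Gamma\le\eta_0$ on $[R_0,S]$ and both intervals $\pm[S/2,S]$ contain contacts. Then both intervals $\pm[R,2R]$ contain contacts for every $R\in[R_0,S/4]$.*

*Proof.* (a) By scaling take $R=1$. Suppose there are counterexamples with $c=1/k$. Since $\psi$ is not affine, $\liminf B_k>0$. Hence $\int_{J_k}(\rho_k/B_k)^2d\nu_k\to0$. Along a subsequence, $\rho_k/B_k$ converges uniformly on $[-1,1]$ to a function $\theta\psi-\ell$ of supremum norm one. This function vanishes on an interval of length $\epsilon$. Strict concavity of $\psi$ forces $\theta=0$ and then $\ell=0$, a contradiction.

(b) For a gap of length at least $\epsilon R$, Lemma 1(b), (1) and part (a) give $cRB^2\le3B\,\Gamma(R)R^{\alpha+1}$. Hence $\Gamma(R)\ge c^2/3$.

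(c) Otherwise $[R,2R]$ or its reflection lies in a gap $(a,b)\subset[-S,S]$. Put $R'=\max(|a|,|b|)\in[R_0,S]$. The gap has length at least $R'/2$, contradicting (b). ∎

Let $H=1_{[0,\infty)}$. Let $\mathcal Z$ be the class of functions $Z=w+\mu H$, with $w$ continuous, such that
$$\|Z\|:=\sup_t|Z(t)|/(1+|t|)<\infty.$$
Almost every Brownian path lies in $\mathcal Z$. A *canonical fit* for $Z\in\mathcal Z$ is a fit on $\mathbb R$ to the data $(dt,\psi,Z)$. For these data $\Delta=0$, and $\Gamma(R)\le4\|Z\|R^{-\alpha}$ when $R\ge1$.

**Lemma 3.** *Let $(g_k,D_k)$ be fits to $(\nu_k,f_k,Z_k)$ on intervals exhausting $\mathbb R$. Suppose that $\Delta_k(R)\to0$ for every $R$, and that $Z_k\to Z\in\mathcal Z$ locally uniformly. Suppose also that, for some $R_0$, each interval $\pm[R,2R]$ with $R\ge R_0$ contains a contact for all large $k$. Then a subsequence of $(g_k,D_k)$ converges locally uniformly to a canonical fit $(g,D)$ for $Z$, and $g(t)=O(|t|^\alpha)$ at infinity.*

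*Proof.* For each large $R$ we eventually have $\Delta_k(32R)+\Gamma_k(32R)\le1/64$. Choose contacts in the six intervals $\pm[R,2R]$, $\pm[4R,8R]$, $\pm[16R,32R]$, and group them into three consecutive pairs. Lemma 1(a) gives points
$$z_1\in[-32R,-4R],\quad z_2\in[-2R,2R],\quad z_3\in[4R,32R]$$
with $|g_k(z_j)|\le CR^\alpha$. By concavity, $|g_k|\le C'R^\alpha$ on $[-4R,4R]$, with $C'$ depending only on $\alpha$. So a subsequence converges locally uniformly to a concave $g$ with the stated growth.

Up to an affine function, $D_k$ is the second primitive of $(f_k-g_k)\nu_k+dZ_k$ started at $0$, and this primitive converges locally uniformly. The affine functions have bounded coefficients, because $D_k$ vanishes somewhere in each of $\pm[R_0,2R_0]$. Along a further subsequence, therefore, $D_k\to D\ge0$ with $D''=(\psi-g)\,dt+dZ$. If $D(t)>0$, then $g_k$ is eventually affine on a fixed neighbourhood of $t$, and so is $g$. ∎

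## 3. The limit problem

**Proposition 4.**

*(a) Each $Z\in\mathcal Z$ has a unique canonical fit $(G[Z],D[Z])$.*

*(b) If $Z_k\to Z$ locally uniformly in $\mathcal Z$ and $\sup_k\|Z_k\|<\infty$, then $G[Z_k]\to G[Z]$ and $D[Z_k]\to D[Z]$ locally uniformly.*

*(c) Suppose $\kappa=dZ_1-dZ_2$ is a finite signed measure with compact support. Put $g_i=G[Z_i]$ and $u=g_1-g_2$. Then $u^2$ and $g_1^2-g_2^2$ are integrable, and*
$$\int g_2\,d\kappa+\tfrac12\int u^2\;\le\;\tfrac12\int(g_1^2-g_2^2)\;\le\;\int g_1\,d\kappa-\tfrac12\int u^2.\tag{3}$$
*If $\kappa$ is a nonzero multiple of $\delta_0$, then $u\not\equiv0$.*

*Proof.* **Existence.** Take $\nu_k=k^{-1}\sum_{|j|\le k^2}\delta_{j/k}$ and $f_k=\psi$. Let $Z_k(t)=Z(\lfloor kt\rfloor/k)$ on $[-k,k]$, extended by constants. The maximizer of (2) is a fit with contacts at $\pm k$. Apply Lemma 2(c) with $S=k$, and then Lemma 3.

**Gaps and growth.** Let $(g,D)$ be any canonical fit. If $g$ were affine on a half-line, then on that half-line
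$$D(t)=-\frac{|t|^{\alpha+2}}{(\alpha+1)(\alpha+2)}+O(|t|^3),$$
contradicting $D\ge0$. So all components of $\{D>0\}$ are gaps. Apply Lemma 2(b) to each gap $(a,b)$ at the scale $\max(|a|,|b|)$. It shows that the longest gap meeting $[-R,R]$ has length $o(R)$. It also shows that $\pm[R,2R]$ contain contacts for $R\ge R_0$, where $R_0$ depends only on a bound for $\|Z\|$. Lemma 3, applied to a constant sequence, gives $g(t)=O(|t|^\alpha)$.

**Decay.** Let $(g_i,D_i)$ be any canonical fits for $Z_1,Z_2$ as in (c). Put $V=D_2-D_1$. Then
$$V''=u\,dt-\kappa,\qquad Vg_1''=D_2g_1''\le0,\qquad Vg_2''=-D_1g_2''\ge0.\tag{4}$$
In particular $Vu''\le0$.

We have $V\ge0$ at zeros of $D_1$ and $V\le0$ at zeros of $D_2$. So there is $l=l(R)=o(R)$ such that every subinterval of $[-4R,4R]$ of length $l$ contains two zeros of $V$. For large $R$, the set $A_R=\{R/2\le|t|\le4R\}$ misses the support of $\kappa$, and $V''=u$ there. Divide $A_R$ into intervals with lengths in $[l,2l]$. Each contains a zero of $V$ and, by Rolle's theorem, a zero of $V'$. Thus, in $L^2(A_R)$,
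$$\|V'\|\le2l\|u\|,\qquad\|V\|\le4l^2\|u\|.\tag{5}$$

Let $\chi\ge0$ be smooth, supported in $A_R$, and equal to $1$ on $\{R\le|t|\le2R\}$, with $|\chi'|\le C/R$ and $|\chi''|\le C/R^2$. Then
$$0\ge\int\chi V\,du'=\int(\chi V)''u=\int\big(\chi u^2+2\chi'V'u+\chi''Vu\big).$$
Write $e_j=\int_{2^j\le|t|\le2^{j+1}}u^2$. By (5), for each $\eta\in(0,1)$ there is $j_0$ such that
$$e_j\le\eta\max(e_{j-1},e_j,e_{j+1})\qquad(j\ge j_0).$$
Iterate this $j-j_0$ times and use the growth bound:
$$e_j\le\eta^{j-j_0}\max_{0\le i\le2j}e_i\le C\eta^{j-j_0}\,2^{2j(2\alpha+1)}.$$
Since $\eta$ is arbitrary, the $L^2(A_R)$ norm of $u$ decays faster than every power of $R$. By (5), so do those of $V$ and $V'$. This proves the integrability claims.

**Conclusion.** Now let $\chi$ be a smooth nonnegative cutoff equal to $1$ near $0$, and put $\chi_R=\chi(\cdot/R)$. By the decay,
$$\int\chi_RV\,dg_i'=\int g_i\,(\chi_RV)''\longrightarrow\int g_iu-\int g_i\,d\kappa .$$
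So (4) gives $\int g_1u\le\int g_1d\kappa$ and $\int g_2u\ge\int g_2d\kappa$, which is (3).

If $\kappa=0$, then (3) forces $u=0$. If $u=0$ and $\kappa=\mu\delta_0$, then on each half-line $V$ is affine and has infinitely many zeros. Hence $V=0$ and $\mu=0$. This proves uniqueness and the last claim of (c). Part (b) follows from Lemma 3 and uniqueness. ∎

For $\alpha=2$ and Brownian $Z$, part (a) is the theorem of [11]. We need it for the perturbed paths as well. By (b), $G$ and $D$ are Borel functions of the path.

### Proof of Theorem 1

Fix a continuous $w\in\mathcal Z$ and put $g_\mu=G[w+\mu H]$. By Proposition 4, $m$ is continuous, and for $\mu\ne\mu'$,
$$(\mu-\mu')\{m(\mu)-m(\mu')\}\ge\int(g_\mu-g_{\mu'})^2>0 .$$
Let $R=|\mu|^{1/(\alpha+1)}$. By scaling and Proposition 4(b), as $\mu\to\pm\infty$,
$$R^{-\alpha}m(\mu)=G[R^{-\alpha-1}w(R\,\cdot)\pm H](0)\to G[\pm H](0).$$
Since $G[0]=\psi$, strict monotonicity gives $\pm G[\pm H](0)>0$. So $m$ is onto, which proves (a).

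Let $\varphi$ be bounded with compact support, and let $K(t)=\int_0^t\varphi$. Define
$$\Phi(\theta,\mu)=\tfrac12\int\big(G[w+\theta K+\mu H]^2-G[w]^2\big).$$
By (3) and Proposition 4(b), $\Phi$ is $C^1$, with
$$\partial_\mu\Phi=G[w+\theta K+\mu H](0),\qquad\partial_\theta\Phi=\int\varphi\,G[w+\theta K+\mu H].$$
In particular $\Phi(0,\mu)=\int_0^\mu m$. The maximum defining $\mathbb T(y)$ is attained at $\mu(y)$, and $\mathbb T'(y)=2\mu(y)$. This proves (b).

To exclude atoms we use the standard decomposition of Wiener measure along lines. For $\varphi\ne0$ in $L^2$, we can write $W=W^\perp+\Theta K$, where $\Theta$ is a nondegenerate normal variable independent of $W^\perp$. Hence a Borel set of paths is null if it meets each line $\{w+\theta K:\theta\in\mathbb R\}$ only in isolated points.

*No atom at $d>0$.* For the path $w+\theta K$,
$$\tfrac12\mathbb T(y)=\Phi(\theta,0)+\max_\mu\{\mu y-\Phi(\theta,\mu)\}.$$
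The maximizer is continuous in $\theta$, because $\partial_\mu\Phi$ is continuous and strictly increasing in $\mu$. So the derivative of this expression at $\theta=0$ is $\int\varphi(g_0-g_{\mu(y)})$. The event
$$\Big\{\mathbb T(y)=d,\ \int\varphi(g_0-g_{\mu(y)})\ne0\Big\}$$
is therefore null. If $\mathbb T(y)>0$, then $g_0\ne g_{\mu(y)}$. So these events cover $\{\mathbb T(y)=d\}$ as $\varphi$ runs over indicators of rational intervals.

*No atom at $0$.* First, $D[W](0)>0$ almost surely. Indeed, if $D(0)=0$, then $D'(0)=0$ and $0\le D(t)=\int_0^tW+O(t^2)$. But Brownian scaling and Blumenthal's zero-one law give $\liminf_{t\downarrow0}t^{-3/2}\int_0^tW\le-1$ almost surely.

Now suppose $D[w]>0$ on $[-\epsilon,\epsilon]$. Take $\varphi=(2\epsilon)^{-1}1_{[-\epsilon,\epsilon]}$ and $\zeta(t)=(\epsilon-|t|)_+^2/(4\epsilon)$, so that $\zeta''=\varphi-\delta_0$. By Proposition 4(b), for small $|\theta|$ the pair
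$$\big(G[w+\theta H],\ D[w+\theta H]+\theta\zeta\big)$$
is the canonical fit for $w+\theta K$. Hence $G[w+\theta K](0)=m(\theta)$ near $\theta=0$, and this is strictly increasing. So the event $\{g_0(0)=y,\ D[W]>0\text{ on }[-\epsilon,\epsilon]\}$ is null. Taking the union over rational $\epsilon$ gives $P(\mathbb T(y)=0)=P(g_0(0)=y)=0$. ∎

## 4. From tilted estimators to the likelihood ratio

In regression, "log-likelihood" means $-(2\sigma^2)^{-1}$ times the residual sum of squares. A *$\mu$-tilted estimator* is a rescaled maximizer $g$ of the log-likelihood plus $\mu g(0)$. Put
$$L_n(y)=T_n(v_0+a_ny)/(2\sigma^2).$$
If $g$ is $\mu$-tilted, then $g(0)$ maximizes $\mu y-L_n(y)$. Conversely, the estimator constrained by $g(0)=y$ is $\mu$-tilted for every subgradient $\mu$ of $L_n$ at $y$.

Sections 5 and 6 supply processes $W_n\Rightarrow W$ and a number $\delta>0$ with the following properties. Here $S=\delta/h_n$, $M<\infty$ is arbitrary, and statements about tilted estimators hold uniformly over all of them with $|\mu|\le M$.

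- **(P1)** With probability tending to one, $L_n$ is finite and convex and tilted estimators exist.
- **(P2)** With probability tending to one, each tilted estimator is a fit to some data $(\nu,f_n,Z)$. For every fixed $R$, $\Delta(R)+\sup_{[-R,R]}|Z-W_n-\mu H|\to0$ in probability.
- **(P3)** For large $n$, $E\sup_{J\subset[-R,R]}W_n(J)^2\le CR$ whenever $1\le R\le2S$.
- **(P4)** With probability tending to one, $\Delta\le\eta_0/2$ on $[1,S]$, all increments of $Z-W_n$ are at most $2M$ in absolute value, and both intervals $\pm[S/2,S]$ contain contacts.

*Proof of Theorem 2, given (P1)–(P4).* By (P3), Markov's inequality and summation over dyadic scales, for $\eta>0$ and $R_0\ge1$,
$$P\Big(\exists R\in[R_0,S]:\sup_{J\subset[-R,R]}|W_n(J)|>\eta R^{\alpha+1}\Big)\le C\eta^{-2}R_0^{-2\alpha-1}.\tag{6}$$
Let $E_n$ be the event that all tilted estimators with $|\mu|\le M$ satisfy the hypotheses of Lemma 2(c). By (6) and (P4), $\liminf P(E_n)$ is arbitrarily close to one when $R_0$ is large.

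By Skorokhod's theorem we may assume that $W_n\to W$ locally uniformly almost surely. We attach the samples using their conditional laws given $W_n$, and complete the probability space. We claim that for all $M$ and $R$,
$$\sup_{|\mu|\le M}\ \sup_{g\ \mu\text{-tilted}}\ \sup_{[-R,R]}|g-g_\mu|\to0\quad\text{in probability.}\tag{7}$$

Suppose instead that, along a subsequence, the left side exceeds $\epsilon$ with probability at least $2\epsilon$. Pass to a further subsequence along which (P2) holds almost surely for all integer $R$. Choose $R_0$ so that $P(E_n)\ge1-\epsilon$ for large $n$. With probability at least $\epsilon$, the exceedance and $E_n$ occur together infinitely often.

Fix such an outcome, and take offending estimators whose tilts $\mu_n$ converge to some $\mu$. By Lemmas 2(c) and 3 and uniqueness, a subsequence of them converges to $g_\mu$. Also $g_{\mu_n}\to g_\mu$, by Proposition 4(b). This contradiction proves (7).

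Every subsequence now has a further subsequence along which (7) holds almost surely for all $M,R$, and (P1) holds eventually. Work along it. Let $m_n(\mu)$ be the value at $0$ of a $\mu$-tilted estimator. This is a subgradient at $\mu$ of the convex conjugate $L_n^*$, and $L_n^*(0)=-\min L_n=0$. Therefore
$$L_n^*(\mu)=\int_0^\mu m_n\longrightarrow\int_0^\mu m$$
locally uniformly.

Given $R$, choose $M$ with $m(-M)<-R$ and $m(M)>R$. For large $n$ and $|y|\le R$, the supremum in $L_n(y)=\sup_\mu\{\mu y-L_n^*(\mu)\}$ is attained only in $[-M,M]$. Hence $2L_n\to\mathbb T$ uniformly on $[-R,R]$.

For $y=0$ the maximizers are the subgradients of $L_n$ at $0$, and they converge to $\mu(0)$. So (7) also gives the convergence of both estimators. ∎

## 5. Verification for regression

Put $t_i=(x_{ni}-x_0)/h_n$ and $N_n=nph_n\to\infty$. Define
$$\nu_n=N_n^{-1}\sum_i\delta_{t_i},\qquad dW_n=\sigma^{-1}N_n^{-1/2}\sum_i\xi_{ni}\delta_{t_i},\qquad W_n(0)=0.$$
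Up to a constant, the log-likelihood is
$$Q_n(g)=\int g\,dW_n-\tfrac12\int(g-f_n)^2d\nu_n .$$

For large $n$ there are two distinct design points on each side of $x_0$. Concavity then bounds $|g(0)|$ by a multiple of $\max_i|g(t_i)|$. So $Q_n(g)+\mu g(0)$ attains its maximum for every $\mu$. The profile $L_n$ is finite, and convex because $Q_n$ is concave. This is (P1). By (2), tilted estimators are fits to $(\nu_n,f_n,W_n+\mu H)$.

Suppose $\inf R_n>0$ and $R_nh_n\to0$. Then
$$\Delta(R_n)\to0,\qquad R_n^{-1/2}W_n(R_n\,\cdot)\Rightarrow W.\tag{8}$$
The first statement follows from (S), (D) and the monotonicity of $F_n$. The second is the functional central limit theorem for independent arrays: (D) and (E) give convergence of the variance function, and uniform integrability gives Lindeberg's condition. This proves (P2).

Since (8) holds for all such sequences,
$$\lim_{\delta\downarrow0}\ \limsup_n\ \sup_{1\le R\le\delta/h_n}\Delta(R)=0.\tag{9}$$
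Choose $\delta$ so that $\Delta\le\eta_0/2$ on $[1,2S]$ for large $n$. Then $\nu_n[-R,R]\le3R$ in that range, and Doob's inequality gives (P3).

It remains to find the contacts in (P4). For an interval $J$, let $\Pi_J$ be the orthogonal projection of $\mathbb R^n$ onto the span of the three vectors obtained by evaluating $1_J$, $t1_J$ and $f_n1_J$ at the $t_i$. We claim that
$$U_n:=\sigma^{-1}\max_J|\Pi_J\xi|=o_P(\sqrt n).\tag{10}$$
Given $\eta>0$, truncation and centring give $\xi=\xi'+\xi''$, where $E|\xi''|^2\le\eta n$ and the coordinates of $\xi'$ are independent, centred and uniformly bounded. There are $O(n^2)$ projections, each of rank at most three. Hoeffding's inequality therefore gives $\max_J|\Pi_J\xi'|=O_P(\sqrt{\log n})$. Since $|\Pi_J\xi''|\le|\xi''|$ and $\eta$ is arbitrary, (10) follows.

Suppose that $[S/2,S]$ or its reflection contains no contact. It then lies in a gap, because $D$ vanishes outside the convex hull of the grid. Let $\ell$ be the affine function equal to $g$ on this gap. Put $\rho=f_n-\ell$ and $B=\sup_{[-S,S]}|\rho|$. With $J$ from Lemma 1(b), put $A^2=\int_J\rho^2d\nu_n$.

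Lemma 1(b) with Cauchy–Schwarz, and Lemma 2(a) with $\epsilon=1/2$, give respectively
$$A^2\le AU_n+MB,\qquad A^2\ge cSB^2\ge c^3S^{2\alpha+1}.$$
Hence
$$c^{3/2}S^{\alpha+1/2}\le A\le U_n+M(cS)^{-1/2}.$$
The left side is a positive constant times $\sqrt n$. By (10), this inequality has probability tending to zero. This proves (P4). ∎

## 6. Verification for log-concave densities

Let $P_0$ be the true law, $\Omega$ the interior of its support, and $\mathbb P_n$ the empirical measure. Almost surely, $X_{(1)}<x_0<X_{(n)}$ for all large $n$.

**Convexity of the profile.** Let $\mathcal C_n$ be the set of concave $r$ that are finite exactly on $[X_{(1)},X_{(n)}]$, are affine between grid points, and satisfy $\int e^r\le1$. This set is convex. Interpolating a log-density of finite likelihood on the grid gives an element of $\mathcal C_n$.

Conversely, let $r\in\mathcal C_n$ have $\int e^r<1$, and let $\ell$ be a supporting line at $x_0$. Take a compact interval containing the data on which $\int e^\ell\ge1$. Extend $r$ concavely to this interval, steeply enough to keep its integral below one. Some convex combination of the extension and $\ell$ is then a log-density on the interval. It dominates $r$ and has the same value at $x_0$.

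So both suprema in $T_n$ may be taken over $\mathcal C_n$, and $T_n$ is convex. Every value $v$ is feasible, as a steep tent function shows.

**Existence and consistency.** The tilted problem is to maximize $\mathbb P_nr+\theta r(x_0)$ over $\mathcal C_n$. Here $\theta=\mu/(na_n)\to0$ uniformly in $|\mu|\le M$. We adapt the usual compactness argument (compare [8]) to allow $\theta<0$.

For $r\in\mathcal C_n$ put $B=\max r=r(z)$ and $\lambda=B-\mathbb P_nr\ge0$. Let $q_n(x)=\min\{\mathbb P_n(-\infty,x],\mathbb P_n[x,\infty)\}$. For $x\in[X_{(1)},X_{(n)}]$,
$$B-r(x)\le\lambda/q_n(x),\qquad\lambda\ge e^B\,\mathbb P_n|\cdot-z|-1.\tag{11}$$
The first inequality holds because $r\le r(x)$ on one side of $x$. For the second, put $s=B-r(x)$. Concavity gives
$$1\ge|x-z|e^B\,\frac{1-e^{-s}}s\ge\frac{|x-z|e^B}{1+s}.$$
Thus $s\ge e^B|x-z|-1$, and we average over the data.

Almost surely, $q_n(x)$ has a positive limit for every $x\in\Omega$, and $\liminf_n\inf_z\mathbb P_n|\cdot-z|>0$. So for large $n$ the objective is at most $(1+\theta)B-\lambda/2$. By (11), a lower bound on the objective then bounds $|B|$ and $\lambda$ uniformly in $n$ and $\theta$. For fixed $n$ the superlevel sets are therefore compact, so maximizers exist and $T_n$ is finite. This proves (P1).

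Let $r_n$ be any maximizers with $\theta_n\to0$. Comparison with the interpolant of $r_0$ gives
$$\mathbb P_nr_n+\theta_nr_n(x_0)\ge P_0r_0+o(1),$$
and $P_0r_0$ is finite by log-concavity. Thus the $r_n$ are uniformly bounded above and, by (11), eventually bounded at each point of $\Omega$. Every subsequence has a further subsequence converging locally uniformly on $\Omega$ to a concave $r$.

By Fatou's lemma, $\int_\Omega e^r\le1$. Uniform convergence on compact subsets of $\Omega$, with the uniform upper bound elsewhere, gives $P_0r\ge\limsup\mathbb P_nr_n\ge P_0r_0$. The equality case of Gibbs' inequality forces $r=r_0$ on $\Omega$. Hence, almost surely, the maximizers converge to $r_0$ locally uniformly on $\Omega$, uniformly over $|\mu|\le M$.

**Tilted estimators are fits.** Since $1+\theta>0$, a maximizer $r$ has $\int e^r=1$. It therefore also maximizes $\mathbb P_nr+\theta r(x_0)-(1+\theta)\log\int e^r$. As in [7], apply the perturbations used after (2) to the signed measure
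$$\varrho=\mathbb P_n+\theta\delta_{x_0}-(1+\theta)e^r\,dx.$$
They show that $\int(x-s)_+\,\varrho(ds)$ is nonnegative and vanishes at the kinks of $r$.

With $\omega=\int_0^1e^{sr+(1-s)r_0}ds$, we have near $x_0$
$$\varrho=(r_0-r)\,\omega\,dx+(\mathbb P_n-P_0)+\theta\delta_{x_0}-\theta e^r\,dx.$$
Multiply by $na_n$ and change variables to $t$. On the rescaling of a fixed neighbourhood of $x_0$, the tilted estimator is then a fit to $(\nu,f_n,Z)$, where
$$\nu(dt)=\frac{\omega(x_0+h_nt)}p\,dt,\qquad Z(t)=W_n(t)+\mu H(t)-\mu\int_{x_0}^{x_0+h_nt}e^r ,$$
and $W_n(J)=na_n(\mathbb P_n-P_0)(x_0+h_nJ)$ with $W_n(0)=0$.

Since $nph_na_n^2=1$, the process $W_n$ is the normalized local empirical process. It converges weakly to $W$, because $h_n\to0$ and $nh_n\to\infty$ [14, Theorem 2.11.22]. For any interval $J_0$, the maximal inequality [14, Theorem 2.14.1] gives
$$E\sup_{J\subset J_0}|(\mathbb P_n-P_0)(J)|^2\le CP_0(J_0)/n.$$
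The density is bounded, so (P3) holds.

Consistency gives $\omega\to e^{r_0}$ uniformly near $x_0$. Together with (S), this proves (P2), and the bound on $\Delta$ in (P4) for small $\delta$. The increments of $Z-W_n$ are at most $2M$ in absolute value.

Finally, (S) implies that for small $\delta$ the function $r_0$ is not affine on either of the intervals $x_0\pm[\delta/2,\delta]$. By consistency, all tilted estimators eventually have a kink in each of them. This proves (P4) and completes the proof of Theorem 2. ∎

## 7. Corners: proof of Theorem 3

We use the notation of Section 5 with $\alpha=1$. Lemma 1, (P1), (P3), (6) and (8)–(10) did not use $\alpha>1$; for (P3) and (6) we take $\delta$ small. By concavity, $f_n(t)\le-|t|$.

Let $g$ be the rescaled null-constrained estimator. Then $g(0)=0$, and $g$ is a fit to $(\nu_n,f_n,W_n+\mu H)$ for some $\mu$.

**Step 1: bounds at a large scale.** Fix a small $\delta$ and put $S=\delta/h_n$, so that $S^3$ is a constant times $n$. By (9), for large $n$ every subinterval of $[-4S,4S]$ of length $S$ has $\nu_n$-mass at least $S/2$. Put $\rho=f_n-g$.

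If both $[S,2S]$ and $[3S,4S]$ contain contacts, Lemma 1(a) and (P3) give $\inf_{[S,4S]}|\rho|=O_P(S^{-1/2})$. Otherwise one of these intervals lies in a gap. The tilt contributes nothing to Lemma 1(b), because $\rho(0)=0$. So $\int_J\rho^2d\nu_n\le U_n^2$, and $\inf_{[S,4S]}|\rho|\le(2/S)^{1/2}U_n$. In either case the infimum is $o_P(S)$. The same holds on the negative half-line.

By a diagonal argument this remains true for $S_n=\delta_n/h_n\to\infty$, with $\delta_n\to0$ slowly enough. On each half-line, $g(t)/|t|$ is nonincreasing in $|t|$. Together with (S), this gives numbers $\epsilon_n\to0$ such that, with probability tending to one,
$$g(t)\ge-(1+\epsilon_n)|t|\quad(|t|\le S_n),\qquad g(\pm4S_n)\le-4(1-\epsilon_n)S_n.\tag{12}$$

**Step 2: an upper bound.** Fix $\epsilon\in(0,1)$ and let
$$\phi(t)=\big(g(t)+(1-\epsilon)t\big)_+1_{\{t\ge0\}}.$$
On the event (12), for large $n$, we have $\{\phi>0\}=(0,b)$ for some $0\le b\le4S_n$. The function $g-\phi$ is concave and vanishes at $0$. Optimality of $g$ therefore gives
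$$\int\phi\,(g-f_n)\,d\nu_n\le\int\phi\,dW_n.$$
On $(0,b)$ we have $g-f_n\ge\epsilon t$ and $\phi$ is concave. In particular $\phi\ge\frac14\max\phi$ on $[b/4,3b/4]$. If $b\ge1$ and $n$ is large, then (9) and (1) yield
$$\epsilon b^2/64\le3\sup_{J\subset[0,b]}|W_n(J)|.$$
By (6), $b=O_P(1)$. The negative half-line is symmetric.

Choose $R_n\to\infty$ with $R_n=o(S_n)$ and $\epsilon_nR_n^{3/2}\to0$. Steps 1 and 2 and concavity show that
$$g(R_nt)/R_n\to-|t|\quad\text{locally uniformly, in probability.}\tag{13}$$

**Step 3: improving the fit.** For $s>0$ let $\tau_s(t)=(s-|t|)_+$ and
$$\phi_s=\|\tau_s\|_2^{-1}R_n^{-1/2}(s+g/R_n)_+ .$$
Fix $A>0$. For large $n$, the function $g-A\phi_s$ is a nondecreasing concave function of $g$, and so is concave. Hence
$$L_n(0)\ge Q_n(g-A\phi_s)-Q_n(g)=-A\int\phi_s\,dW_n+A\int\phi_s(g-f_n)\,d\nu_n-\frac{A^2}2\int\phi_s^2d\nu_n .$$

By (8) and (13), the last integral tends to $1$ in probability. With probability tending to one, $\phi_s$ is supported in $[-2sR_n,2sR_n]$, where $g-f_n\ge-2s\epsilon_nR_n$ by (12). So the middle integral is at least $-O_P(\epsilon_nR_n^{3/2})=-o_P(1)$.

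By (13) and concavity, the derivative of $(s+g(R_n\cdot)/R_n)_+$ converges to $\tau_s'$ in $L^1$, in probability. Integration by parts and (8) then give, jointly for finitely many $s$,
$$\int\phi_s\,dW_n\Rightarrow N_s:=\|\tau_s\|_2^{-1}\int\tau_s\,dW .$$
Each $N_s$ is standard normal, and $\operatorname{Cov}(N_s,N_{s'})=O(\sqrt{s/s'})$ for $s<s'$. Taking enough widely separated values of $s$ makes $P(\min_sN_s<-A)$ arbitrarily close to one. Therefore $P(L_n(0)>A^2/4)\to1$. Since $A$ is arbitrary, the theorem follows. ∎
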